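\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbf E}
\newcommand{\Pp}{\mathbf P}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\title{The limiting spectral distribution of random uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The adjacency tensor of a $k$-uniform hypergraph on $n$ vertices has $n(k-1)^{n-1}$ eigenvalues. We determine their limiting distribution for the Erd\H{o}s--R\'enyi random hypergraph, for every fixed $k\ge3$ and every fixed edge probability $p\in(0,1)$. After division by $\sqrt{p(1-p)n^{k-1}/(k-1)!}$, their empirical distribution converges almost surely to a rotation invariant law on a disc. The mass $\tau$ which this law puts outside the radius $r$ is given by $\int_0^\infty\exp(-\tau s-r^2s^{k-1})\dd s=1$. The same limit holds for any bounded, nonconstant, independent and identically distributed real edge weights. Thus for hypergraphs the semicircle law is replaced by a deformation of the circular law, although the tensors are real and symmetric. The proof writes the logarithm of the hyperdeterminant as an average of $n$ integrals over projective space, and evaluates them by first moment estimates and a small ball estimate at exponentially small scales.
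\end{abstract}

\section{Introduction}

Eigenvalues of tensors were introduced by Qi \cite{Qi} and Lim \cite{Lim} in 2005. Since the paper of Cooper and Dutle \cite{CD}, they have been the basis of a spectral theory of uniform hypergraphs.

Let $\A$ be a tensor of order $k$ and dimension $n$, and put $d=k-1$. In terms of Shao's product \cite{Shao}, $\A x$ is the vector with components $\sum a_{ii_2\cdots i_k}x_{i_2}\cdots x_{i_k}$, and the unit tensor satisfies $\mathbb Ix=x^{[d]}=(x_1^d,\dots,x_n^d)^T$. The hyperdeterminant $\det\A$ is the resultant of the system $\A x=0$, normalized by $\det\mathbb I=1$. The characteristic polynomial $\det(\lambda\mathbb I-\A)$ is monic of degree $N=nd^{n-1}$. Its roots, counted with multiplicity, form the spectrum of $\A$. The adjacency tensor of a $k$-uniform hypergraph has the entry $1/d!$ at each ordering of each edge, and zeros elsewhere. Shao \cite{Shao} showed that its spectrum is an isomorphism invariant.

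What does this spectrum look like for a typical hypergraph? For graphs the answer is Wigner's semicircle law. For hypergraphs the problem was put forward by Cooper \cite{Cooper}, who bounded the spectral radius of a centered adjacency tensor by $O(n^{d/2}\sqrt{\log n})$. Liu and Bu \cite{LB} recently showed, for even $k$, that the correct order is $n^{d/2}$. Limit laws are known for other objects attached to random tensors: the solutions of $\A x=\lambda x$ for nonsymmetric complex Gaussian tensors \cite{BB}, a measure defined by trace invariants \cite{Bonnin,Gurau}, and the roots of a polynomial defined by Grassmann integrals \cite{DLST}. To our knowledge the distribution of the spectrum itself was not known for any $k\ge3$.

In this paper we determine this distribution for all $k\ge3$. The eigenvalues are complex, so their moments do not determine it. As in the proofs of the circular law \cite{BC,TV}, we compute the logarithm of the characteristic polynomial instead. For matrices this is done through singular values, and we need a substitute for them.

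In section 2 we express $\log|\det\A|$ through $n$ integrals against probability measures on projective space. These integrals take the place of the logarithms of the singular values.

In section 3 we compare the value and the Jacobian of our random map at a fixed point with Gaussian models.

In section 4 we prove a small ball estimate at exponentially small scales. Our arithmetic condition is modelled on the least common denominator of Rudelson and Vershynin \cite{RV}. The idea of bounding the set of structured vectors by choosing the vector at random comes from \cite{CJMS,Tik}.

In section 5 we show that the points where the map is very small contribute little to the integrals.

In section 6 we find the limits of the integrals and prove the main theorem.

We now define the limit. The function
\[
\mathcal J(\tau,y)=\int_0^\infty e^{-\tau s-ys^d}\dd s\qquad(\tau,y\ge0)
\]
is strictly decreasing in each variable, with $\mathcal J(\tau,0)=1/\tau$ and $\mathcal J(0,y)=\Gamma(1+1/d)y^{-1/d}$.

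\begin{definition}
Let $r_k=\Gamma(1+1/d)^{d/2}$. For $0\le y\le r_k^2$ define $T(y)\in[0,1]$ by $\mathcal J(T(y),y)=1$, and put $T(y)=0$ for $y>r_k^2$. Let $\mu_k$ be the rotation invariant probability measure on $\C$ with $\mu_k(|z|>r)=T(r^2)$.
\end{definition}

\begin{example}
The measure $\mu_k$ has density $-T'(|z|^2)/\pi$ on the disc $|z|<r_k$. For $k=3$ the radius is $\sqrt\pi/2$, and the density is $2/\pi$ at the center and $1/\pi$ at the boundary. For $k=2$ the definition gives $T(y)=1-y$, which is the circular law.
\end{example}

\begin{theorem}\label{main}
Fix $k\ge3$, a real number $m$, and a bounded real random variable $\xi$ with mean $0$ and variance $1$. Let $\xi_f$ be independent copies of $\xi$, indexed by the $k$-subsets $f$ of $[n]$. Let $\A_n$ be the symmetric tensor with the entry $(m+\xi_f)/d!$ at each ordering of $f$, and with zeros at repeated indices. Let $\lambda_1,\dots,\lambda_N$ be its spectrum and put $s_n=\sqrt{n^d/d!}$. Then, almost surely,
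\[
\frac1N\sum_{i=1}^N\delta_{\lambda_i/s_n}\longrightarrow\mu_k\qquad\text{weakly as }n\to\infty .
\]
\end{theorem}

No relation between different values of $n$ is assumed. Taking for $\xi$ a normalized Bernoulli variable gives the following.

\begin{corollary}
Fix $k\ge3$ and $0<p<1$, and make each $k$-subset of $[n]$ an edge independently with probability $p$. Then the empirical distribution of the spectrum of the resulting hypergraph, divided by $s_n\sqrt{p(1-p)}$, converges almost surely to $\mu_k$. The same holds for the centered adjacency tensor. In particular, only $o(N)$ of the eigenvalues are real, and the largest multiplicity of an eigenvalue is $o(N)$.
\end{corollary}

We use the following notation. The Euclidean and operator norms are denoted by $\|\cdot\|$, and $\theta\cdot y=\sum\theta_iy_i$. The power sums and the elementary symmetric polynomials are $p_r$ and $E_r$. For a set or tuple $\alpha$ of indices, $x^\alpha=\prod_{i\in\alpha}x_i$, and $\partial_\theta x^\alpha$ is its derivative in the direction $\theta\in\C^n$. We put $S=\{x\in\C^n:\|x\|^2=n\}$, with uniform probability measure $\sigma$. The integer $n$ is always large. Positive constants $c,C$ may change from line to line and may depend on all fixed parameters. Likewise $M$ denotes a quantity of the form $(\log n)^C$. \emph{High probability} means probability at least $1-\exp(-n^c)$.

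\section{The hyperdeterminant as an average of $n$ integrals}

This section is deterministic. Let $F:\C^n\to\C^n$ be a homogeneous polynomial map of degree $d$ with resultant $\det F\ne0$. For $x\in S$ put
\[
w(x)=\|F(x)\|^2/n .
\]
We identify phase invariant functions and measures on $S$ with those on $\mathbb P^{n-1}$. Let
\[
\omega=\frac{\ii}{2\pi}\partial\bar\partial\log\|x\|^2,\qquad
\omega_F=\frac{\ii}{2\pi d}\partial\bar\partial\log\|F\|^2=\omega+\frac{\ii}{2\pi d}\partial\bar\partial\log w .
\]

\begin{definition}
For $0\le j\le n-1$, let $\nu_j=\omega_F^j\wedge\omega^{n-1-j}$ and $I_j=\int\log w\dd\nu_j$.
\end{definition}

The two forms are semipositive and cohomologous. So each $\nu_j$ is a probability measure, and $\nu_0=\sigma$. The next lemma is a version of the known relation between resultants and Monge--Amp\`ere energies (see \cite{BaBe,DeM}). We include a proof.

\begin{lemma}\label{energy}
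We have $I_0\ge I_1\ge\dots\ge I_{n-1}$. There is a number $\gamma_{n,d}$, independent of $F$, such that
\[
\frac2N\log|\det F|+\gamma_{n,d}=\frac1n\sum_{j=0}^{n-1}I_j .
\]
\end{lemma}

\begin{proof}
Write $\varphi=\log w$. By Stokes' theorem,
\[
I_{j+1}-I_j=-\frac1{2\pi d}\int\ii\,\partial\varphi\wedge\bar\partial\varphi\wedge\omega_F^j\wedge\omega^{n-2-j}\le0 .
\]
Now differentiate along $F+tP$ at $t=0$, so that $\dot\varphi=2\re(P\cdot\bar F)/\|F\|^2$. By Stokes' theorem again,
$\dot I_j=(j+1)\int\dot\varphi\dd\nu_j-j\int\dot\varphi\dd\nu_{j-1}$. Hence $\frac1n\sum\dot I_j=\int\dot\varphi\dd\nu_{n-1}$.

We use two properties of the resultant \cite[Chapter 3]{CLO}. First, $\det(UF)=(\det U)^{d^{n-1}}\det F$ for every matrix $U$. Second, as a function of one component, the resultant is proportional to the product of the values of that component at the $d^{n-1}$ common projective zeros of the others. It follows that, for every orthonormal basis $y_1,\dots,y_n$, the derivative of $2\log|\det F|$ is $\sum_i\sum_{[F(x)]=[y_i]}\dot\varphi(x)$. Averaging over the basis gives $N\int\dot\varphi\dd\nu_{n-1}$. The formula follows because the set $\{\det F\ne0\}$ is connected.
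\end{proof}

Let $H=F'(x)$ be the Jacobian matrix, let $\eta_1\ge\dots\ge\eta_n$ be the eigenvalues of $H^*H/d$, and put
\[
\Delta_y(x)=\det(H^*H/d+y)\qquad(y>0).
\]
Restrict $H$ to $x^\perp$ and project it orthogonally to $F(x)^\perp$. Let $\varrho_1\ge\dots\ge\varrho_{n-1}$ be the squared singular values of this map, divided by $d$. By interlacing, $\eta_{i+2}\le\varrho_i\le\eta_i$ (with $\eta_{n+1}=0$).

\begin{lemma}\label{density}
\textup{(1)} For $y>0$, $\ \mathrm d\nu_j/\mathrm d\sigma\le w^{-j}E_j(\eta)\le w^{-j}y^{-(n-j)}\Delta_y$.

\textup{(2)} If $\alpha=j/(n-1)\in(0,1)$ and $w(x)\ge t>0$, then $\mathrm d\nu_j/\mathrm d\sigma\le n^2\det\bigl(\frac\alpha t H^*H/d+1-\alpha\bigr)$.

\textup{(3)} For $s>0$, $\ \int\prod_i(\varrho_i/w+s)\dd\sigma=(1+s)^{n-1}$.
\end{lemma}

\begin{proof}
The eigenvalues of $\omega_F$ relative to $\omega$ are $\varrho_i/w$. Thus $\mathrm d\nu_j/\mathrm d\sigma=E_j(\varrho/w)/\binom{n-1}j$, which gives (1) and (3). For (2) use also $\binom{n-1}j\alpha^j(1-\alpha)^{n-1-j}\ge1/n$ and $1-\alpha\ge1/n$.
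\end{proof}

The next lemma shows that $x\cdot x$ is small for a $\nu_j$-typical point. This is why the real symmetric structure of the tensor is not visible in the limit.

\begin{lemma}\label{holo}
If $P$ is a homogeneous polynomial of degree $r\ge1$ and $j\le n-2$, then
\[
\int_S|P|^2\dd\nu_j\le\frac n{n-1-j}\int_S\|\nabla P\|^2\dd\nu_j .
\]
\end{lemma}

\begin{proof}
Let $g=n^r|P|^2/\|x\|^{2r}$. Computing in the chart $x+x^\perp$ gives $\frac{\ii}{2\pi}\partial\bar\partial g=\chi-rg\,\omega$, where $\chi$ is semipositive and has trace at most $n\|\nabla P\|^2$ relative to $\omega$. Diagonalizing $\omega_F$ shows that
\[
\chi\wedge\omega_F^j\wedge\omega^{n-2-j}\le\frac{\tr\chi}{n-1-j}\,\nu_j .
\]
Finally, $\int\partial\bar\partial g\wedge\omega_F^j\wedge\omega^{n-2-j}=0$.
\end{proof}

\section{The random map and its Jacobian}

We now fix $z\in\C\setminus\mathbb R$ and apply the notation of section 2 to
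\[
F(x)=s_n^{-1}\A_nx-zx^{[d]}=G(x)+h(x)-zx^{[d]},
\]
where
\[
G_i(x)=s_n^{-1}\sum_{f\ni i}\xi_fx^{f\setminus i},\qquad h_i(x)=ms_n^{-1}\sum_{f\ni i}x^{f\setminus i}.
\]
In this section we prove some a priori bounds, and then the Gaussian comparisons. Note that $F$ and its first two derivatives are always bounded by $n^C$ on $S$.

By Hoeffding's inequality and a net of size $C^n$, the multilinear form of $\A_n-\E\A_n$ is at most $C\sqrt n$ on all $k$-tuples of unit vectors with high probability (this standard argument is written out in \cite[Lemma 3.2]{LB}). Call this event $\Omega_0$. It does not depend on $z$, and on it $\|G'(x)\|\le C$ whenever $\|x\|\le\sqrt n$. Put
\[
b(x)=1+|m\,p_1(x)|/\sqrt n,\qquad X_K=\{x\in S:\ b(x)\le K,\ \|x^{[d]}\|^2\le Kn\}.
\]

\begin{lemma}\label{apriori}
\textup{(1)} For $\|x\|\le\sqrt n$ we can write $h=h_0\one+h_1$, where $h_0$ is a scalar and
\[
|h_0|\le Cb^d,\qquad b^d\le C(1+|h_0|),\qquad\|h_1\|\le Cb^{d-1}.
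\]
The matrix $h'(x)$ is the sum of a matrix of rank at most $d$ and one of norm at most $Cb^{d-1}/\sqrt n$. For fixed $K$, both $h_0$ and $h_1$ are $C$-Lipschitz on $\{\|x\|\le\sqrt n,\ b\le K\}$.

\textup{(2)} On $\Omega_0$, for all $x\in S$ and all $j$,
\[
b^{2d}+\|x^{[d]}\|^2/n\le C(1+w),\qquad E_j(\eta)\le C^n(1+w)^{j(1-1/d)} .
\]

\textup{(3)} On $\Omega_0$, $\int w\dd\sigma\le C(1+|z|^2)$, with $C$ independent of $z$.
\end{lemma}

\begin{proof}
(1) We may assume $m\ne0$. We have $h_i=ms_n^{-1}\sum_{t=0}^d(-x_i)^tE_{d-t}(x)$. Let $h_0$ be the term $t=0$. Since $|p_t|\le n^{t/2}$ for $t\ge2$, Newton's identities give
\[
|E_t|\le Cb^tn^{t/2},\qquad\|\nabla E_t\|\le Cb^{t-1}n^{t/2},\qquad|E_d-p_1^d/d!|\le Cb^{d-2}n^{d/2}.
\]
Also $\|x^{[t]}\|\le n^{t/2}$ for $t\ge1$. All the assertions follow. In $h'$, differentiating the factors $E_{d-t}$ gives the part of low rank, and differentiating $x_i^t$ gives the small part.

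(2) At least $n/2$ coordinates have $|x_i|^2\le2$. Restricting $F$ to them gives $|h_0|\sqrt{n/2}\le\|F\|+C\sqrt n+\|h_1\|$. By (1) this bounds $h_0$ and $b$. The bound on $x^{[d]}$ then follows from $z\ne0$.

Next, the $(i+d)$th singular value of $H$ is at most $Cb^{d-1}$ plus the $i$th largest of the numbers $C|x_l|^{d-1}$. Since $\prod_l(1+|x_l|^{d-1})\le C^n$, we get $\eta_1\cdots\eta_j\le C^nb^{2j(d-1)}$, and $E_j(\eta)\le2^n\eta_1\cdots\eta_j$.

(3) Under $\sigma$, all moments of $b$ and of $x_1$ are bounded.
\end{proof}

Put $\Lambda_y(x)=\E\log\Delta_y(x)$. The next proof follows the method of Guionnet and Zeitouni \cite{GZ}.

\begin{lemma}\label{conc}
Let $\kappa=n^{-1/100}$. For $x\in S$ and $\kappa^6\le y\le n$,
\[
\Pp\bigl(|\log\Delta_y(x)-\Lambda_y(x)|>n^{3/4}\bigr)\le\exp(-n^{4/3}).
\]
There is an event $\Omega_1\subset\Omega_0$ of high probability on which $|\log\Delta_y(x)-\Lambda_y(x)|\le2n^{3/4}$ for all such $x$ and $y$.
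\end{lemma}

\begin{proof}
We have $\log\Delta_y=\frac12\tr g\left(\begin{smallmatrix}0&H\\H^*&0\end{smallmatrix}\right)$ with $g(t)=\log(t^2/d+y)$. The derivative of $g$ has total variation at most $C/\sqrt y$, so $g$ is a difference of two convex $C/\sqrt y$-Lipschitz functions. The matrix $H$ is affine in $(\xi_f)$, and $\|G'(x)\|_{HS}^2\le\frac Cn\sum\xi_f^2$ by the Cauchy--Schwarz inequality. Thus $\log\Delta_y$ is a difference of two convex $C/\sqrt y$-Lipschitz functions of $(\xi_f)$.

By Talagrand's inequality \cite{Tal}, a convex $1$-Lipschitz function of independent, uniformly bounded variables deviates from its mean by $t$ with probability at most $Ce^{-ct^2}$. This proves the first assertion. The second follows from a net of size $n^{Cn}$, because $\log\Delta_y(x)$ is $n^C$-Lipschitz in $(x,y)$.
\end{proof}

We keep the notation $\kappa=n^{-1/100}$. Call $x\in S$ \emph{balanced} if $|p_2(x)|\le n^{3/4}$ and $|p_k(x)|\le n^{3/4}$.

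For the rest of this section $K$ is fixed, $x\in X_K$ and $q=p_2(x)/n$. Since $d\ge2$, we have $\max|x_i|^2\le C\sqrt n$ and $\sum|x_i|^3\le Cn$. Hence, for $1\le r\le d$,
\begin{equation}\label{sym}
\frac{r!}{n^r}E_r(|x_1|^2,\dots,|x_n|^2)=1+O(n^{-1/2}),\qquad\frac{r!}{n^r}E_r(x_1^2,\dots,x_n^2)=q^r+O(n^{-1/2}).
\end{equation}
The same holds if one or two of the variables are omitted.

\begin{lemma}\label{laplace}
\textup{(1)} Let $x\in X_K$ be balanced, $0<\gamma\le\kappa^{-5}$ and $u=\gamma/(1+\gamma)$. Then
\[
\E e^{-\gamma\|F(x)\|^2}\le e^{n^{0.9}}(1+\gamma)^{-n}\exp\bigl(-u\|zx^{[d]}-h(x)\|^2\bigr).
\]

\textup{(2)} For fixed $\varepsilon>0$ and $x\in\{\pm1\}^n$, $\ \sup_v\Pp(\|G(x)-v\|\le\varepsilon\sqrt n)\le(3\varepsilon)^n$.
\end{lemma}

\begin{proof}
We have $\theta\cdot G(x)=s_n^{-1}\sum_f\xi_f\partial_\theta x^f$. By \eqref{sym}, the quantity $Q(\theta)=\frac12\operatorname{Var}(2\re\theta\cdot G)$ satisfies
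\begin{equation}\label{var}
Q(\theta)=\|\theta\|^2+\frac dn|\theta\cdot\bar x|^2+\re\Bigl(q^d\,\theta\cdot\theta+\frac dnq^{d-1}(\theta\cdot x)^2\Bigr)+O(n^{-1/2}\|\theta\|^2).
\end{equation}
Also $s_n^{-3}\sum_f|\partial_\theta x^f|^3\le Cn^{-d/2}\|\theta\|^3$, and $|\E e^{\zeta\xi}|\le\exp(\frac12\re\zeta^2+C|\zeta|^3)$ for all $\zeta\in\C$. Therefore
\begin{equation}\label{mgf}
\bigl|\E e^{2\re\beta\cdot G+2\ii\re\theta\cdot G}\bigr|\le e^{Q(\beta)-Q(\theta)+n^{0.6}}\qquad\text{if }\|\beta\|^2,\|\theta\|^2\le n\kappa^{-6}.
\end{equation}
Let $\theta$ have independent circular complex Gaussian coordinates with $\E|\theta_i|^2=\gamma$. Completing the square and using $e^{-\gamma\|y\|^2}=\E_\theta e^{2\ii\re\theta\cdot y}$, we obtain for all $v,\beta\in\C^n$
\begin{equation}\label{tilt}
\E e^{-\gamma\|G-v\|^2}\le e^{\|\beta\|^2/\gamma-2\re\beta\cdot v}\;\E_\theta\bigl|\E e^{2\re\beta\cdot G+2\ii\re\theta\cdot G}\bigr|.
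\end{equation}
If $\|\beta\|^2\le Cn$, then $\E e^{2\re\beta\cdot G}\le C^n$. So the range $\|\theta\|^2>n\kappa^{-6}$ contributes at most $e^{-cn/\kappa}$ to $\E_\theta$, which is negligible.

For (1) take $v=zx^{[d]}-h(x)$ and $\beta=u\bar v$. Then $\|v\|^2\le Cn$ and $v\cdot x=zp_k-h_0p_1-h_1\cdot x=O(n^{3/4})$. By \eqref{var},
\[
Q(\beta)-Q(\theta)\le u^2\|v\|^2-\|\theta\|^2+O(n^{0.81})
\]
in the range of \eqref{mgf}. Now use $\E_\theta e^{-\|\theta\|^2}=(1+\gamma)^{-n}$ and $u^2/\gamma-2u+u^2=-u$.

For (2) take $\beta=0$ and $\gamma=\varepsilon^{-2}$. Here $Q(\theta)\ge2\|\re\theta\|^2-o(n)$, so \eqref{tilt} is at most $e^{o(n)}(1+2\gamma)^{-n/2}$. Apply Markov's inequality.
\end{proof}

Let $\Xi=-zd\operatorname{diag}(x_i^{d-1})$. Let $\Gamma$ be an $n\times n$ matrix of independent circular complex Gaussian entries with variance $d/n$.

\begin{lemma}\label{ginibre}
If $x\in X_K$ is balanced and $y\ge\kappa^6$, then
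\[
\Lambda_y(x)\le n^{0.9}+\log\E\det\bigl((\Gamma+\Xi)^*(\Gamma+\Xi)/d+y\bigr).
\]
\end{lemma}

\begin{proof}
Let $\Phi(Y)=\log\det(Y^*Y/d+y)$ and $W=G'(x)=\sum_f\xi_fW_f$. By Lemma \ref{apriori}(1) and interlacing, $\Phi(H)=\Phi(W+\Xi)+O(\log n+\sqrt{n/y})$. By Jensen's inequality, it suffices to compare $\E\Phi(W+\Xi)$ with $\E\Phi(\Gamma+\Xi)$.

We first claim that, for fixed matrices $B,B'$ of norm at most $1$,
\begin{equation}\label{cov}
\E\tr(BWB'W^*)=\frac dn\tr B\tr B'+O(n^{1/2}),\qquad\E\tr(BWB'W)=O(n^{3/4}).
\end{equation}
The matrix $W$ is symmetric with zero diagonal, and $W_{ij}=s_n^{-1}\sum_{f\ni i,j}\xi_fx^{f\setminus\{i,j\}}$. Expand each trace, and sort the products of two entries of $W$ by the number of distinct indices.
\begin{itemize}
\item Two indices. By \eqref{sym}, $\E|W_{ij}|^2=d/n+O(n^{-3/2})$ and $\E W_{ij}^2=O(n^{-5/4})$. These terms give the right sides of \eqref{cov}.
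\item Three indices. The expectation is at most $Cn^{-2}|x_a||x_{a'}|$, where $a,a'$ are the unshared indices. By the Cauchy--Schwarz inequality these terms contribute $O(n^{1/2})$.
\item Four indices. The expectation is at most $Cn^{-3}$ times the product of the four $|x_a|$. Since $\sum|B_{ij}||x_i||x_j|\le n^{3/2}$, these terms contribute $O(1)$.
\end{itemize}
This proves \eqref{cov}. For $\Gamma$ the same formulas hold without error terms.

Write $\widetilde Y=\left(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\right)$ and $\mathcal R=(\widetilde Y-\ii\sqrt{dy})^{-1}$. The second derivative of $\Phi$ in a direction $V$ is $\Phi''[V]=-\re\tr(\mathcal R\widetilde V\mathcal R\widetilde V)$, and the third is $O(y^{-3/2}\|V\|_{HS}^3)$. Moreover $\sum_f\|W_f\|_{HS}^3\le Cn^{1-d/2}\le C$. Put $Y_t=\Xi+\sqrt t\,W+\sqrt{1-t}\,\Gamma$. Taylor expansion in each $\xi_f$ and Gaussian integration by parts give
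\[
\frac{\mathrm d}{\mathrm dt}\E\Phi(Y_t)=\frac12\E\bigl(\Phi''(Y_t)[W^\circ]-\Phi''(Y_t)[\Gamma^\circ]\bigr)+O(y^{-3/2}),
\]
where $W^\circ,\Gamma^\circ$ are independent copies. By \eqref{cov}, applied to the blocks of $\mathcal R$, this is $O(n^{3/4}/y+y^{-3/2})=O(n^{0.81})$.
\end{proof}

\section{Small ball probabilities at exponentially small scales}

The vector $G(x)$ may take only finitely many values, and its coordinates are dependent. In this section we show that, for most $x$, it nevertheless behaves like a vector with a smooth density, down to the scale $\varepsilon_*$ below. Put
\[
\delta=\kappa^{1/(50k)},\qquad R=\exp\bigl(n(\log n)^{1/3}\bigr),\qquad\varepsilon_*=\exp\bigl(-n(\log n)^{1/4}\bigr),
\]
and let $\langle t\rangle$ be the distance from $t\in\mathbb R$ to the nearest integer.

\begin{definition}
A vector $x\in\C^n$ with $\|x\|\le2\sqrt n$ is \emph{generic} if the following hold.

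(G1) For each $u\in\C$ with $|u|\le R^{10}$, we have $\langle\re ux_i\rangle\ge\delta\min(1,|u|)$ for all but at most $n/\sqrt{\log n}$ indices $i$.

(G2) There are disjoint sets $I,J\subset[n]$ of size $g=\lfloor n^{2/3}\rfloor$ such that the set of $u\in\C$ with $|u|\le R^{10}$ and $\sum_{i\in I,j\in J}\langle\re ux_ix_j\rangle^2\le\delta^2g^2/4$ has area at most $\exp(n^{3/4})$.

A point $x\in S$ is \emph{good} if $tx$ is generic for some $t\in[1/2,2]$. Let $\mathcal B$ be the set of the other points of $S$.
\end{definition}

\begin{lemma}\label{bad}
$\sigma(\mathcal B)\le\exp(-cn\sqrt{\log n})$.
\end{lemma}

\begin{proof}
Let $x$ be a standard complex Gaussian vector. Its norm and direction are independent, so it suffices to bound the probability that $\|x\|\le2\sqrt n$ and (G1) or (G2) fails. For $|u|\ge1$ we have $\Pp(\langle\re ux_i\rangle\le3\delta)\le C\delta$.

Take a $\delta/n$-net of $1\le|u|\le R^{10}$. Outside an event of probability $R^{21}2^n(C\delta)^{n/\sqrt{\log n}}$, each $u$ in this range satisfies $\langle\re ux_i\rangle\ge2\delta$ with at most $n/\sqrt{\log n}$ exceptions. For $0<|u|<1$ apply this to $\lceil1/|u|\rceil u$. This gives (G1).

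Now fix $I,J$. Let $\mathcal V$ be the set of $v\in\C$ with $\langle\re vx_i\rangle\le\delta$ for at least half of the $i\in I$. If $|v|\ge1$, then $\Pp(v\in\mathcal V)\le q$, where $q=2^g(C\delta)^{g/2}=\exp(-\Theta(g\log n))$. For $j\in J$ let $\gamma(u)$ be the probability that $ux_j\in\mathcal V$, given $(x_i)_{i\in I}$. Then $\E\gamma(2^s)\le2q$ when $2^s\ge1/q$. Comparing Gaussian densities gives $\gamma(u)\le4\gamma(2^s)$ when $2^{s-1}\le|u|\le2^s$. So, outside an event of probability $2n^2\sqrt q$, we have $\gamma(u)\le4\sqrt q$ for all $1/q\le|u|\le R^{10}$.

If $u$ belongs to the set in (G2), then $ux_j\in\mathcal V$ for at least half of the $j\in J$. Thus the part of that set with $|u|\ge1/q$ has conditional expected area at most $\pi R^{20}2^g(4\sqrt q)^{g/2}\le q$. Since $\pi q^{-2}+1\le\exp(n^{3/4})$, the pair $I,J$ fails with probability at most $q^{1/3}$. There are $\lfloor n/2g\rfloor$ disjoint pairs, so (G2) fails with probability at most $n^{-cn}$.
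\end{proof}

In the next four lemmas $x$ is generic, and $[n]=V\cup V'$ is a fixed partition into two sets of size at least $n/3$. \emph{Almost all} means all but a proportion which tends to $0$ uniformly as $n\to\infty$. For example, $|x_i|\le1/\delta$ for almost all $i$. Linear and multilinear maps on $\C$ are understood over $\mathbb R$, and $|\cdot|$ denotes their norm.

\begin{lemma}\label{multi}
Let $B:\C^r\to\mathbb R$ be $r$-linear, with $1\le r\le2k$ and $|B|\le R^9$. Then
\[
\langle B(x_\alpha)\rangle\ge\delta^r\min(1,|B|)\quad\text{for almost all }\alpha\in V^r,
\]
where $x_\alpha=(x_{\alpha_1},\dots,x_{\alpha_r})$. Hence if $\langle B(x_\alpha)\rangle\le\varepsilon<\delta^r$ for a fixed positive proportion of the $\alpha$, then $|B|\le\varepsilon\delta^{-r}$.
\end{lemma}

\begin{proof}
Start with unit arguments at which $|B|$ is attained, and replace them one at a time by $x_{\alpha_1},\dots,x_{\alpha_r}$. By (G1) with $|u|=1$, each of the first $r-1$ steps loses at most a factor $\delta$ in absolute value, for almost all choices of the index. At the last step apply (G1) to the remaining linear form, whose norm lies between $\delta^{r-1}|B|$ and $R^{10}$.
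\end{proof}

\begin{lemma}\label{linear}
Let $r\in\{d,k\}$ and $0\le\varepsilon\le\delta^{6k}$. Let $B$ be an $r$-linear form and $\psi\in\C^V$, with $|B|\le R^2$ and all $|\psi_i|\le R^2$. Suppose that $|\psi_i|\le\delta^{6k}$ for at least half of the $i\in V$, and that
\begin{equation}\label{hyp}
\langle B(x_\alpha)+\re\partial_\psi x^\alpha\rangle\le\varepsilon\quad\text{for almost all }\alpha\in V^r.
\end{equation}
Then there is a linear map $L:\C\to\C$ with $|\psi_i-L(x_i)|\le\varepsilon\delta^{-3k}$ for almost all $i\in V$.
\end{lemma}

\begin{proof}
Let $U=\{i\in V:|\psi_i|\le\delta^{6k},\ |x_i|\le1/\delta\}$, so that $|U|\ge|V|/3$. For $\alpha\in U^r$ we have $|\partial_\psi x^\alpha|\le k\delta^{5k+1}$. So Lemma \ref{multi} gives $|B|\le\delta^{4k}$. For $\alpha=(i,\beta)$ with $\beta\in U^{r-1}$, the expression in \eqref{hyp} therefore has the form
\begin{equation}\label{expr}
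\re(\psi_ix^\beta)+\ell_\beta(x_i),\qquad\ell_\beta\text{ linear},\quad|\ell_\beta|\le2\delta^{3k+1}.
\end{equation}
For almost all $i\in V$ it follows that $\langle\re\psi_ix^\beta\rangle\le3\delta^{3k}$ for almost all $\beta\in U^{r-1}$. Then $|\psi_i|\le\delta^{2k}$ by Lemma \ref{multi}. So for almost all $(i,\beta)$ the absolute value of \eqref{expr} is less than $1/2$, and hence at most $\varepsilon$.

By Lemma \ref{multi} we can choose $\beta,\beta'\in U^{r-1}$ such that this last bound holds for almost all $i$, and $|\im(x^\beta\overline{x^{\beta'}})|\ge\delta^{2r-2}$. Solving the two real linear equations for $\psi_i$ gives the result, with error at most $2\varepsilon\delta^{-3(r-1)}$.
\end{proof}

\begin{lemma}\label{lattice}
Let $R^{-2}\le\rho\le\delta$, and let $(v_\alpha)$ be a finite family in $\mathbb R^{V'}$. Then there is $a\in\mathbb Z^{V'}$ with
\[
\|a\|\le n,\qquad\delta\rho\le|a\cdot x|\le\rho/\delta,\qquad\sum_\alpha(a\cdot v_\alpha)^2\le\delta^{-4}\sum_\alpha\|v_\alpha\|^2 .
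\]
\end{lemma}

\begin{proof}
Choose $a$ with probability proportional to $\exp(-\pi\delta^3\|a\|^2-\pi|a\cdot x|^2/\rho^2)$. On any Euclidean lattice, the distribution proportional to $e^{-\pi\|v\|^2}$ has second moment at most $1/2\pi$ in each unit direction \cite[Lemma 1.3]{Ban}. Hence $\E|a\cdot x|^2\le\rho^2$, and $\E(a\cdot v)^2\le\delta^{-3}\|v\|^2$ for real $v$. So the three upper bounds hold with probability $1-o(1)$.

It remains to prove the lower bound. Let $Z(s)$ be the mean of $e^{-\pi|a\cdot x|^2/s^2}$ for the distribution proportional to $e^{-\pi\delta^3\|a\|^2}$. Then
\[
Z(s)=s^2\int_\C e^{-\pi s^2|u|^2}\Psi(u)\dd u,\qquad\Psi(u)=\prod_{j\in V'}\varphi(\re ux_j),
\]
where, by Poisson summation, $\varphi(t)=\sum_le^{-\pi(t+l)^2/\delta^3}/\sum_le^{-\pi l^2/\delta^3}$. We have
\[
e^{-\pi t^2/\delta^3}\le\varphi(t)\le\min\bigl(1,Ce^{-\pi\langle t\rangle^2/\delta^3}\bigr).
\]
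Thus $\int_{|u|\le1}\Psi\ge n^{-2}$, while (G1) gives $\Psi(u)\le e^{-cn/\delta}$ for $1\le|u|\le R^{10}$. Consequently $Z(s)=(1+o(1))s^2\int_{|u|\le1}\Psi$, uniformly for $R^{-3}\le s\le\delta$. For our random $a$ this gives $\Pp(|a\cdot x|<\delta\rho)\le e^\pi Z(\delta\rho)/Z(\rho)\le C\delta^2$.
\end{proof}

For $\theta\in\C^n$ define $D(\theta)^2=\sum_f\langle\re\partial_\theta x^f\rangle^2$, the sum being over all $k$-subsets of $[n]$.

\begin{lemma}\label{arith}
If $\|\theta\|\le R$ and $D(\theta)^2\le n^{d-1/10}$, then $n^d\|\theta\|^2\le\delta^{-20k}D(\theta)^2$.
\end{lemma}

\begin{proof}
Write $D=D(\theta)$, and write $\re\partial_\theta x^f$ as an integer plus an error $\epsilon_f$, with $\sum\epsilon_f^2=D^2$. For a linear map $L:\C\to\C$ let $Lx=(L(x_i))_i$. Let $Q$ be the least number such that, for some $L$, we have $|\theta_i-L(x_i)|\le Q$ for at least half of the $i\in V$. Clearly $Q\le R$. By (G1), every $L$ which achieves a bound at most $R$ has $|L|\le2R/\delta$. So the minimum exists. Fix a minimizing $L$ and put $\psi=\theta-Lx$.

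\emph{Step 1: $Q\le\delta^{6k}$.} Suppose not. Apply Lemma \ref{lattice} with $\rho=\delta^{6k+1}/Q$ and $v_\alpha=(\epsilon_{\alpha\cup j})_{j\in V'}$, where $\alpha$ runs over the $d$-subsets of $V$. Put $y=a\cdot x$. Then
\[
\sum_{j\in V'}a_j\re\partial_\theta x^{\alpha\cup j}=\re\bigl((a\cdot\theta)x^\alpha+y\,\partial_{Lx}x^\alpha\bigr)+\re\partial_{y\psi}x^\alpha .
\]
The first term on the right is a $d$-linear form in $x_\alpha$ of norm at most $R^2$. By Markov's inequality, the left side is within $\varepsilon=\delta^{-3}n^{-1/20}$ of an integer for almost all $\alpha$. Also $|y\psi_i|\le\delta^{6k}$ for at least half of the $i\in V$. Apply Lemma \ref{linear} to $y\psi$ and divide by $y$. The minimality of $Q$ gives
\[
Q\le\varepsilon\delta^{-3k}/(\delta\rho)=\varepsilon\delta^{-9k-2}Q<Q,
\]
a contradiction.

\emph{Step 2: almost all coordinates in $V$ are small.} Put $\varepsilon_1=\delta^{-1}Dn^{-k/2}$. Then $\langle\re\partial_\theta x^\alpha\rangle\le\varepsilon_1$ for almost all $\alpha\in V^k$. By Step 1, Lemma \ref{linear} applies to $\psi$ with $r=k$. It gives a linear map $L'$ with $|\theta_i-L'(x_i)|\le\varepsilon_1\delta^{-3k}$ for almost all $i\in V$, and $|L'|\le2R/\delta$ as before. The form
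\[
B(y_1,\dots,y_k)=\re\sum_sL'(y_s)\prod_{t\ne s}y_t
\]
then has $\langle B(x_\alpha)\rangle\le\varepsilon_1\delta^{-4k}$ for almost all $\alpha$. So $|B|\le\varepsilon_1\delta^{-5k}$. Write $L'(y)=Ay+A'\bar y$. For $|y|=1$ we have $B(y,\dots,y)=k\re(Ay^k+A'y^{k-2})$. Since $k\ge3$, taking Fourier coefficients gives $|L'|\le2|B|$. Hence $|\theta_i|\le\varepsilon_1\delta^{-6k}$ for almost all $i\in V$.

\emph{Step 3: all coordinates are small.} Fix $i\in[n]$ and put $D_i^2=\sum_{f\ni i}\epsilon_f^2$. Since $\partial_\theta x^{\alpha\cup i}=\theta_ix^\alpha+x_i\partial_\theta x^\alpha$, almost all $\alpha\in V^d$ satisfy
\[
\langle\re\theta_ix^\alpha\rangle\le\delta^{-1}D_in^{-d/2}+|x_i|\varepsilon_1\delta^{-7k}<\delta^d .
\]
By Lemma \ref{multi}, $|\theta_i|\le\delta^{-9k}n^{-d/2}(D_i+|x_i|D/\sqrt n)$. Square and sum over $i$.
\end{proof}

For a fixed $a>0$, call $x$ \emph{$a$-spread} if there are at least $an$ disjoint pairs $\{i,j\}$ with $|x_i|,|x_j|\le1/a$ and $|\im x_i\bar x_j|\ge a$.

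\begin{theorem}\label{fourier}
Let $x\in S$ be good and $a$-spread, and let $\chi(\theta)=\E e^{2\ii\re\theta\cdot G(x)}$. For $t\ge\varepsilon_*^2$,
\[
\int_{\C^n}|\chi(\theta)|e^{-t\|\theta\|^2}\dd\theta\le M^n,\qquad
\int_{\|\theta\|^2\ge n\kappa^{-1/2}}|\chi(\theta)|e^{-t\|\theta\|^2}\dd\theta\le n^{-n}.
\]
Consequently $\sup_v\Pp(\|G(x)-v\|\le\varepsilon\sqrt n)\le M^n\varepsilon^{2n}$ for all $\varepsilon\ge\varepsilon_*$.
\end{theorem}

\begin{proof}
The range $\|\theta\|>R$ contributes less than $n^{-2n}$, because of the Gaussian factor. Let $\xi'$ be an independent copy of $\xi$. Then
\[
|\E e^{\ii s\xi}|\le\exp\bigl(-\tfrac12\E(1-\cos s(\xi-\xi'))\bigr)\le\exp\bigl(-c\,\E\langle s(\xi-\xi')/2\pi\rangle^2\bigr).
\]
Condition on the event $|\xi-\xi'|\ge1$, which has positive probability, and apply Jensen's inequality. We get
\[
|\chi(\theta)|\le\E_\zeta\exp\bigl(-cD(\zeta\theta/s_n)^2\bigr)
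\]
for a random variable $\zeta\in[c,C]$. By homogeneity, we may replace $x$ in $D$ by its generic multiple, at the cost of changing the constants and $a$. Fix $\zeta$ and substitute $\vartheta=\zeta\theta/s_n$. Then $\|\vartheta\|\le R$ and $\mathrm d\theta\le(Cn^d)^n\mathrm d\vartheta$.

\emph{Case 1: the region $D(\vartheta)^2>n^{d-1/10}$.} If $k\ge4$, the volume $(\pi R^2)^n$ is negligible against $e^{-cn^{2.9}}$.

If $k=3$, take $I,J$ from (G2), fix the coordinates of $\vartheta$ in $I\cup J$, and keep in $D^2$ only the sets $\{l,i,j\}$ with $l\notin I\cup J$, $i\in I$, $j\in J$. The integral of $e^{-cD^2/2}$ over $\max_l|\vartheta_l|\le R$ then factors. Each factor involves a sum $\sum_{i,j}\langle\re\vartheta_lx_ix_j+b_{ij}\rangle^2$ with fixed real $b_{ij}$. Two points at which this sum is at most $\delta^2g^2/16$ differ by a point of the set in (G2). So each factor is at most $\exp(n^{3/4})+\pi R^2e^{-c\delta^2g^2}\le2\exp(n^{3/4})$. Hence
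\[
\int_{\|\vartheta\|\le R}e^{-cD^2/2}\dd\vartheta\le(\pi R^2)^{2g}\,2^n\exp(n^{7/4})\le\exp(n^{1.8}).
\]
The remaining factor $e^{-cD^2/2}$ is at most $e^{-cn^{1.9}/2}$. For every $k$, this region contributes less than $n^{-2n}$.

\emph{Case 2: the region $D(\vartheta)^2\le n^{d-1/10}$.} By Lemma \ref{arith} the integrand is at most $\exp(-c\kappa^{2/5}\|\theta\|^2)$. This proves the second inequality. The same lemma gives $\|\vartheta\|\le n^{-1/30}$.

Let $I$ now be the union of $\lfloor n/\log n\rfloor$ of the pairs in the definition of a spread vector. Fix the coordinates of $\vartheta$ in $I$, and keep only the sets $\alpha\cup l$ with $\alpha\subset I$ and $l\notin I$. The integral factors again, now with sums $P(u)=\sum_\alpha\langle\re ux^\alpha+b_\alpha\rangle^2$ on the disc $|u|\le n^{-1/30}$. If $u_0$ minimizes $P$ on this disc, then
\[
4P(u)\ge\sum_\alpha\langle\re(u-u_0)x^\alpha\rangle^2=\sum_\alpha\bigl(\re(u-u_0)x^\alpha\bigr)^2\ge c|I|^d|u-u_0|^2 .
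\]
The last inequality follows by grouping $\beta\cup i$ with $\beta\cup j$ for each of the pairs $\{i,j\}$. Thus this region contributes at most $(Cn^d)^n(C|I|^{-d})^{n-|I|}\le M^n$, which proves the first inequality.

The last assertion follows from Markov's inequality and the identity
\begin{equation}\label{gauss}
t^{-n}e^{-\|y\|^2/t}=\pi^{-n}\int_{\C^n}e^{2\ii\re\theta\cdot y-t\|\theta\|^2}\dd\theta,
\end{equation}
with $t=\varepsilon^2$ and $y=G(x)-v$.
\end{proof}

\section{The small values of the random map}

In this section we first extend the small ball estimate to all points of $S$, after discarding an unlikely event. We then bound the $\nu_j$-measure of the set where $w$ is small. Using Lemma \ref{apriori}(2), fix $K$ such that $\{w\le1\}\subset X_K$ on $\Omega_0$.

\begin{lemma}\label{cover}
Let $x_0\in S$ and $0<\varepsilon\le1$. The probability that $\Omega_0$ holds and some $x\in S$ satisfies $\|x-x_0\|\le\varepsilon\sqrt n$ and $w(x)\le\varepsilon^2$ is at most
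\[
C^n\sup_v\Pp(\|G(x_0)-v\|\le C\varepsilon\sqrt n),
\]
with $C$ independent of $\varepsilon$.
\end{lemma}

\begin{proof}
The map $G$ is $C$-Lipschitz on $\Omega_0$. So it suffices to cover the image of $\{x\in X_K:\|x-x_0\|\le\varepsilon\sqrt n\}$ under $zx^{[d]}-h(x)$ by $C^n$ balls of radius $C\varepsilon\sqrt n$. By Lemma \ref{apriori}(1), one ball suffices for $h_1$, and $Cn$ balls suffice for $h_0\one$. Round $(x^{[d]}-x_0^{[d]})/\varepsilon$ to a vector $v\in\mathbb Z[\ii]^n$. From
\[
|x_i^d-x_{0i}^d|\le d|x_i-x_{0i}|(|x_i|+|x_{0i}|)^{d-1}
\]
we get $\prod(1+|v_i|)\le C^n$. There are at most $C^{3n}\bigl(\sum_{l\in\mathbb Z[\ii]}(1+|l|)^{-3}\bigr)^n$ such vectors $v$.
\end{proof}

\begin{lemma}\label{spread}
There is $a>0$ such that, with high probability, every $x\in S$ with $w(x)\le\kappa$ is $2a$-spread.
\end{lemma}

\begin{proof}
Use Lemma \ref{cover}, Lemma \ref{laplace}(2) and a union bound over $\{\pm1\}^n$. They give a fixed $\varepsilon>0$ such that, with high probability, $w>\varepsilon^2$ at all points within $\varepsilon\sqrt n$ of $\{\pm1\}^n$.

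Suppose that $\Omega_0$ holds, $w(x)\le\kappa$, and $x$ is not $2a$-spread. Delete a maximal family of disjoint pairs as in the definition, and also the indices with $|x_i|>1/(2a)$. At most $8an$ indices are deleted. Since $\sum|x_i|^4\le Cn$, they contribute at most $C\sqrt a\,n$ to $\|x\|^2$. If $a$ is small, some remaining coordinate has modulus at least $1/2$. Multiply $x$ by a phase to make this coordinate real. Then all remaining coordinates have $|\im x_i|\le4a$, so $\|\im x\|^2\le C\sqrt a\,n$.

The vector $G(\re x)$ is real. Taking the imaginary part of $F(x)$ therefore gives
\[
\frac1n\sum_i\Bigl|(\re x_i)^d-\frac{\im h_0(x)}{\im z}\Bigr|\le Ca^{1/4}+o(1).
\]
Put $\rho=|\im h_0/\im z|^{1/d}$. Since $|s-\rho|^d\le|s^d-\rho^d|$ for $s\ge0$, the mean of $(|\re x_i|-\rho)^2$ is at most $(Ca^{1/4}+o(1))^{2/d}$. As $x\in S$, this forces $\rho$ to be close to $1$. So for small $a$ the point $x$ is within $\varepsilon\sqrt n$ of $\{\pm1\}^n$, which has been excluded.
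\end{proof}

\begin{lemma}\label{all}
There is an event $\Omega_2\subset\Omega_1$ of high probability on which the conclusion of Lemma \ref{spread} holds and $\min_Sw>\varepsilon_*^2$, and such that
\[
\Pp(\Omega_2,\ w(x)\le t)\le M^nt^n\qquad(x\in S,\ \varepsilon_*^2\le t\le\kappa).
\]
In particular, $\det F\ne0$ on $\Omega_2$.
\end{lemma}

\begin{proof}
Let $Y$ be the set of $2a$-spread points of $S$, and let $\rho(x)\sqrt n$ be the distance from $x$ to the set of good points. A ball of radius $\varepsilon\sqrt n$ in $S$, with $\varepsilon\le1$, has measure at least $(\varepsilon/C)^{2n-1}$. So Lemma \ref{bad} gives $\max\rho=o(1)$. Points within $o(\sqrt n)$ of $Y$ are $a$-spread. If such a point $x_0$ is good and $\varepsilon_*\le\varepsilon\le1$, then Lemma \ref{cover} and Theorem \ref{fourier} give
\begin{equation}\label{ball}
\Pp\bigl(\Omega_0,\text{ and }w\le\varepsilon^2\text{ somewhere within }\varepsilon\sqrt n\text{ of }x_0\bigr)\le M^n\varepsilon^{2n}.
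\end{equation}

The set $Y\cap\{\rho\le\varepsilon_*\}$ is covered by $(C/\varepsilon_*)^{2n-1}$ balls of radius $4\varepsilon_*\sqrt n$ with good centers. So $w>16\varepsilon_*^2$ on it, except with probability $M^n\varepsilon_*\le e^{-n}$.

Next let $\varepsilon=2^s\varepsilon_*$ with $s\ge0$, and take a maximal $\varepsilon\sqrt n$-separated subset of $Y\cap\{\varepsilon<\rho\le2\varepsilon\}$. The open balls of radius $\varepsilon\sqrt n/2$ around its points are disjoint and lie in $\mathcal B$. Hence $Y\cap\{\varepsilon<\rho\le2\varepsilon\}$ is covered by at most $\sigma(\mathcal B)(C/\varepsilon)^{2n}$ balls of radius $4\varepsilon\sqrt n$ with good centers. So $w>16\varepsilon^2$ on it, except with probability $M^n\sigma(\mathcal B)\le e^{-n}$. There are at most $n^2$ values of $s$.

Let $\Omega_2$ be the event that all these bounds hold, together with $\Omega_1$ and the conclusion of Lemma \ref{spread}. Then $\min w>\varepsilon_*^2$. Moreover, $w(x)\le t\le\kappa$ is possible on $\Omega_2$ only if $x\in Y$ and $\rho(x)<\sqrt t$. In that case \eqref{ball} applies with $\varepsilon=\sqrt t$.
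\end{proof}

For the main theorem we cannot afford a loss of $M^n$, or even of $C^n$. We remove it by extrapolating from moderate scales, where the fact that each $\nu_j$ has mass one gives a sharp bound.

\begin{theorem}\label{tail}
With high probability, for all $1\le\ell\le n$ and $0<t\le\kappa$,
\[
\nu_{n-\ell}(w\le t)\le(t/\kappa^4)^\ell\exp(n^{0.999}).
\]
\end{theorem}

\begin{proof}
Write $\Delta=\Delta_{\kappa^4}$ and $\Lambda=\Lambda_{\kappa^4}$. By Lemma \ref{density}(1) and Markov's inequality, it suffices to prove
\begin{equation}\label{goal}
\E\Bigl[1_{\Omega_2}\int_{w\le\kappa}w^{-n}\Delta\dd\sigma\Bigr]\le\exp(Cn\sqrt\kappa).
\end{equation}
Put $\phi_t(x)=t^{-n}e^{n-nw(x)/t}$. Then $\phi_t\le w^{-n}$ always, and $\phi_t\ge cw^{-n}$ if $(1-1/n)t\le w\le t$.

\emph{Step 1: moderate scales.} Let $\kappa^2\le s\le\kappa$ and $w'=\max(w,\kappa^3)$. Then $\phi_s\le(w')^{-n}$. By interlacing, $\Delta\le n^C\prod(\varrho_i+\kappa^4)$. Thus $\Delta\phi_s\le n^C\prod(\varrho_i/w+\kappa)$, and Lemma \ref{density}(3) gives
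\begin{equation}\label{bezout}
\int\Delta\phi_s\dd\sigma\le n^Ce^{n\kappa}.
\end{equation}
By continuity in $F$, this also holds when $\det F=0$.

\emph{Step 2: extrapolation.} Let $\mathcal G$ be the set of good $a$-spread points of $X_K$. Let $x\in\mathcal G$ and $\varepsilon_*^2\le t\le\kappa$. By \eqref{gauss},
\[
\E\phi_t(x)=(e/\pi)^n\int\E e^{2\ii\re\theta\cdot F(x)}\,e^{-t\|\theta\|^2}\dd\theta .
\]
Restrict the integral to $\|\theta\|^2\le n\kappa^{-1/2}$, and replace $e^{-t\|\theta\|^2}$ by its Taylor polynomial of degree $n$. The Taylor remainder is at most $(n\sqrt\kappa)^{n+1}/(n+1)!\le n^{-cn}$. By both parts of Theorem \ref{fourier}, we obtain a polynomial $P$ of degree at most $n$ with
\[
|\E\phi_t(x)-P(t)|\le n^{-cn}\qquad(\varepsilon_*^2\le t\le\kappa).
\]
By the extremal property of the Chebyshev polynomials, $\max_{[0,\kappa]}|P|\le e^{Cn\sqrt\kappa}\max_{[\kappa^2,\kappa]}|P|$. By Markov's bound on the derivative of a polynomial, the last maximum is at most $Cn^2$ times the mean of $|P|$ on $[\kappa^2,\kappa]$. Therefore
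\begin{equation}\label{extra}
\E\phi_t(x)\le e^{Cn\sqrt\kappa}\int_{\kappa^2}^\kappa\E\phi_s(x)\dd s+n^{-cn}.
\end{equation}

\emph{Step 3.} On $\Omega_2$, the set $\{w\le\kappa\}$ lies in $X_K\cap(\mathcal G\cup\mathcal B)$. It is covered by at most $n^3$ layers $\{(1-1/n)t\le w\le t\}$ with $\varepsilon_*^2\le t\le\kappa$. By Lemma \ref{apriori}, $\Delta\le C^n$ on $X_K$ when $\Omega_0$ holds. By Lemma \ref{conc}, it follows that $\Lambda\le Cn$ on $X_K$.

Fix a layer. By Lemmas \ref{all} and \ref{bad}, its part in $\mathcal B$ contributes at most $M^n\sigma(\mathcal B)\le1$ to \eqref{goal}. Its part in $\mathcal G$ contributes at most $Ce^{2n^{3/4}}\int_{\mathcal G}e^\Lambda\,\E\phi_t\dd\sigma$. For $\kappa^2\le s\le\kappa$ and $x\in\mathcal G$, Lemma \ref{conc} gives
\[
e^\Lambda\,\E\phi_s\le e^{n^{3/4}}\E(\Delta\phi_s)+n^{Cn}e^{-n^{4/3}}.
\]
Together with \eqref{extra} and \eqref{bezout}, this proves \eqref{goal}.
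\end{proof}

\section{The limits of the integrals and the distribution of the spectrum}

In this section we show that $w$ is nearly constant under $\nu_j$, and we deduce Theorem \ref{main}. Since $\nu_j$ has mass one, it suffices to bound from above the mass of all the other values of $w$.

Put $L=|z|^2$. For $0<\alpha<1$, let $u_\alpha\in(0,1)$ be the unique solution of
\[
1-\alpha=(1-u)T(uL),\qquad\text{or equivalently}\qquad\mathcal J\Bigl(\frac{1-\alpha}{1-u},uL\Bigr)=1 .
\]
Put $w_\alpha=\alpha(1-u_\alpha)/u_\alpha$. This is a continuous positive function of $\alpha$.

\begin{lemma}\label{bulk}
Fix $\varepsilon,\varepsilon',K'>0$. Let $\varepsilon n\le j\le n-n/\log^2n$, $\alpha=j/(n-1)$ and $\kappa^5\le t\le K'$. Suppose that either
\textup{(a)} $t\le\alpha(1-\alpha)/2$, or \textup{(b)} $j\le(1-\varepsilon)n$ and $|t-w_\alpha|\ge\varepsilon'$. Then
\[
\E\bigl[1_{\Omega_2}\,\nu_j\bigl(x\text{ balanced},\ t\le w(x)\le(1+1/n)t\bigr)\bigr]\le\exp(-cn/\log^2n).
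\]
\end{lemma}

\begin{proof}
Call the expectation $Z$. Put $\gamma=\alpha/t$ and $u=\gamma/(1+\gamma)$, so that $t=\alpha(1-u)/u$. The points in question lie in $X_K$ for some fixed $K$, and they satisfy $1\le e^{\alpha(n+1)-\gamma\|F(x)\|^2}$. Apply Lemma \ref{density}(2), then Lemmas \ref{conc} and \ref{ginibre} with $y=(1-\alpha)/\gamma$, and then Lemma \ref{laplace}(1). We get
\begin{equation}\label{first}
Z\le e^{Cn^{0.9}+\alpha n}(1+\gamma)^{-n}\int_{X_K}\mathcal D(x)\,e^{-u\|zx^{[d]}-h(x)\|^2}\dd\sigma,
\end{equation}
where $\mathcal D(x)=\E\det\bigl(\gamma(\Gamma+\Xi)^*(\Gamma+\Xi)/d+1-\alpha\bigr)$.

Write $v_i=dL|x_i|^{2d-2}$. Expand the determinant into squared minors by the Cauchy--Binet formula, and expand each minor in the entries of $\Xi$. Distinct minors of $\Gamma$ are orthogonal, so
\begin{align*}
\mathcal D(x)&=\sum_{q=0}^nE_{n-q}(\gamma v)\sum_{l=0}^q\binom ql^2(q-l)!\Bigl(\frac\gamma n\Bigr)^{q-l}(1-\alpha)^l\\
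&=(1+\gamma)^ne^{(1-\alpha)n}\sum_{q=0}^n\pi_q\,\frac{q!}{n^q}\,E_{n-q}(uv).
\end{align*}
Here $\pi_q$ is the probability that a binomial variable with parameters $(q,1-u)$ equals an independent Poisson variable with mean $(1-\alpha)n$. With $\tau=q/n$, Stirling's formula gives
\[
\frac{q!}{n^q}E_{n-q}(uv)\le C\sqrt n\,e^{-n\tau}\prod_i(\tau+uv_i).
\]
In \eqref{first} we may replace $h(x)$ by $\zeta\one$, where $\zeta$ is the point of $n^{-1}\mathbb Z[\ii]$ nearest to $h_0(x)$. This costs a factor $e^{C\sqrt n}$, and there are at most $Cn^2$ possible values of $\zeta$. Since $\|x\|^2=n$, we obtain
\begin{equation}\label{second}
Z\le e^{Cn^{0.9}}\max_{q,\zeta}\ \pi_q\,e^n\int_S\prod_ig(x_i)\dd\sigma,
\end{equation}
where, for $y\in\C$,
\[
g(y)=(\tau+udL|y|^{2d-2})\exp\bigl(-\tau|y|^2-u|zy^d-\zeta|^2\bigr).
\]

Under $\sigma$ the phases are independent and uniform, and $(|x_1|^2,\dots,|x_{n-1}|^2)$ has density $n!/n^n\le C\sqrt n\,e^{-n}$ on a simplex. For $-\tau\le\beta\le1$, insert the factor $1=\prod_ie^{\beta(1-|x_i|^2)}$ and bound the $n$th factor by its supremum. This gives
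\[
e^n\int_S\prod_ig(x_i)\dd\sigma\le n^C\Bigl(\frac1\pi\int_\C g(y)e^{\beta(1-|y|^2)}\dd y\Bigr)^{n-1}.
\]
In the variable $zy^d$, the last integral is the value at $\zeta$ of the convolution of a Gaussian with a radially nonincreasing function. So it is largest at $\zeta=0$. There the bracket equals $\E e^{\beta(1-X)}$, where $X\ge0$ is a random variable with
\[
\Pp(X>s)=e^{-\tau s-uLs^d},\qquad\E X=\mathcal J(\tau,uL).
\]
Thus \eqref{second} becomes
\begin{equation}\label{third}
Z\le e^{Cn^{0.9}}\max_q\ \pi_q\min_{-\tau\le\beta\le1}\bigl(\E e^{\beta(1-X)}\bigr)^{n-1}.
\end{equation}
The minimum is at most $1$, by taking $\beta=0$.

In case (a) we have $1-u\le(1-\alpha)/2$. Chernoff's bounds then give $\pi_q\le e^{-c(1-\alpha)n}$ for all $q$, which suffices.

In case (b) we may assume that (a) fails. Then $(\alpha,u,\tau)$ lies in a fixed compact subset of $(0,1)^2\times[0,1]$ on which $u\ne u_\alpha$. Consider a point of this set. If $\tau(1-u)\ne1-\alpha$, then $\pi_q\le e^{-cn}$ in a neighborhood of it. Otherwise $\tau>0$, and $\E X\ne1$ because $u\ne u_\alpha$. Then a small $\beta$ of the appropriate sign gives $\E e^{\beta(1-X)}\le1-c$ in a neighborhood. By compactness, \eqref{third} is at most $e^{-cn}$.
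\end{proof}

\begin{theorem}\label{limit}
For each $z\in\C\setminus\mathbb R$, almost surely,
\[
\frac1n\sum_{j=0}^{n-1}I_j\longrightarrow-1+\int_0^{|z|^2}\frac{1-T(y)}y\dd y .
\]
\end{theorem}

\begin{proof}
By the Borel--Cantelli lemma, we may assume that $\Omega_2$ and the conclusion of Theorem \ref{tail} hold for all large $n$. Using also Markov's inequality, we may assume the following for all rational $\varepsilon,\varepsilon',K'$ and all large $n$: the masses in Lemma \ref{bulk} are at most $e^{-\sqrt n}$, for all admissible $j$ and all admissible $t$ of the form $\kappa^5(1+1/n)^i$.

Fix a small rational $\varepsilon>0$, and let $\varepsilon n\le j\le n-n/\log^2n$. Each of the following three sets has $\nu_j$-mass $o(1)$ and contributes $o(1)$ to $\int|\log w|\dd\nu_j$.
\begin{itemize}
\item The set $\{w<\kappa^5\}$, by Theorem \ref{tail}.
\item The set $\{w>K'\}$, for large $K'=K'(\varepsilon)$. By Lemmas \ref{density}(1) and \ref{apriori}(2), its mass is at most $C^n(K')^{-j/d}\le e^{-n}$, and $w\le n^C$. This also shows that $\int w\dd\nu_j\le C$.
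\item The set of unbalanced points with $w\ge\kappa^5$. Here $|\log w|\le C\log n$. We have $\|\nabla p_2\|^2=4n$ and $\|\nabla p_k\|^2\le Cn(1+w)$, so by Lemma \ref{holo} its mass is at most $Cn^{-1/2}\log^2n$.
\end{itemize}
Lemma \ref{bulk} now gives, uniformly in $j$,
\[
I_j\ge\log\frac{\alpha(1-\alpha)}2-o(1),\qquad\text{and}\qquad I_j=\log w_\alpha+o(1)\quad\text{if }j\le(1-\varepsilon)n .
\]

By Lemmas \ref{energy} and \ref{apriori}(3), $I_j\le I_0\le C$ for all $j$, and $I_j\ge\log(\varepsilon/4)-o(1)$ for $j<\varepsilon n$. Theorem \ref{tail} gives $I_{n-\ell}\ge-C\log n-n^{0.999}/\ell$, and these bounds sum to $-o(n)$ over $\ell<n/\log^2n$. So the indices outside $[\varepsilon n,(1-\varepsilon)n]$ contribute $O(\varepsilon\log(1/\varepsilon))+o(1)$ to the average. The same bounds show that $\log w_\alpha$ is integrable. Letting $\varepsilon\to0$, we find that the average tends to $\int_0^1\log w_\alpha\dd\alpha$.

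It remains to compute this integral. If $\alpha$ is uniform on $(0,1)$, then $u_\alpha$ has distribution function $A(u)=1-(1-u)T(uL)$. Since $\int_0^1\log\frac{1-u}u\dd u=0$, integration by parts gives
\[
\int_0^1\log\frac{1-u_\alpha}{u_\alpha}\dd\alpha=\int_0^1\frac{A(u)-u}{u(1-u)}\dd u=\int_0^1\frac{1-T(uL)}u\dd u .
\]
Add $\int_0^1\log\alpha\dd\alpha=-1$ and substitute $y=uL$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Consider the subharmonic functions
\[
U_n(z)=\frac1N\sum_{i=1}^N\log|z-\lambda_i/s_n|+\frac{\gamma_{n,d}}2,\qquad
U(z)=-\frac12+\frac12\int_0^{|z|^2}\frac{1-T(y)}y\dd y .
\]
By Lemma \ref{energy}, $U_n(z)=\frac1{2n}\sum_jI_j$ wherever $U_n$ is finite. By Theorem \ref{limit} and Fubini's theorem, almost surely $U_n(z)\to U(z)$ for almost every $z$. On $\Omega_0$ we also have $U_n\le I_0/2\le C+\log(1+|z|)$ for all $z$.

A sequence of subharmonic functions on $\C$ which is locally uniformly bounded above either tends to $-\infty$ locally uniformly, or has a subsequence converging in $L^1_{\mathrm{loc}}$ \cite[Theorem 4.1.9]{Hor}. Applying this to every subsequence shows that $U_n\to U$ in $L^1_{\mathrm{loc}}$. Taking Laplacians, the empirical measures converge vaguely to the Riesz measure of $U$. This measure is rotation invariant, and gives the disc of radius $r$ the mass $r\,\partial_rU=1-T(r^2)$. So it is $\mu_k$. Since $\mu_k$ is a probability measure, the convergence is weak.
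\end{proof}

Our proof uses the boundedness of $\xi$, in particular for the estimates of section 3. By analogy with the circular law \cite{TV}, we expect that it is not needed.

\begin{conjecture}
Theorem \ref{main} holds for every real random variable $\xi$ with mean $0$ and variance $1$.
\end{conjecture}

\end{document}
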